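\documentclass{amsart}
\usepackage{fullpage,enumerate}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zloc}{\ZZ_{(p)}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\Fbar}{\overline{\FF}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calE}{\mathcal{E}}
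\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\hT}{\mathsf{T}}
\newcommand{\hS}{\mathsf{S}}
\newcommand{\vp}{\varphi}
\newcommand{\vs}{\vspace{6pt}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\HIw}{H^1_{\mathrm{Iw}}}

\begin{document}

\title[A converse theorem over cyclotomic extensions]{A converse theorem for Iwasawa cohomology classes over towers of cyclotomic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

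\begin{abstract}
We show that the cyclotomic Iwasawa cohomology of a $p$-adic representation of $G_{\Qp}$ detects whether the representation is global. We formulate an asymptotic reciprocity law for a cohomology class, using only the operators on the associated $(\vp,\Gamma)$-module. For representations of any dimension greater than one that satisfy a residual irreducibility condition, we prove that a non-zero class obeys this law at level $N$ if and only if the representation has dimension two and extends to an odd representation of $G_\QQ$ of tame conductor dividing $N$. In the de Rham case with distinct Hodge--Tate weights, the solutions are exactly the classes that come from Kato's zeta elements.
\end{abstract}

\maketitle

\section{Introduction}
The conjecture of Bloch and Kato \cite{blochkato} expresses special values of $L$-functions in terms of Shafarevich--Tate groups and local Tamagawa numbers. For a modular form over the cyclotomic tower, two of these quantities are read from the same local object, the Iwasawa cohomology $\HIw(\Qp,T)$ of its Galois representation. Lei \cite{lei} used the description of this module by power series to bound the Tamagawa numbers at $p$ (see also \cite[Appendix~A]{llz}). The $L$-values are the dual exponentials of a distinguished class in the same module, the zeta element of Kato \cite{kato}. Unlike the Tamagawa numbers, this class is constructed globally. We show here that it can be recognized locally, and that the existence of a class of its kind forces $T$ to be global.

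Fix a prime $p\ge5$ and a finite extension $E$ of $\Qp$, with ring of integers $\calO$ and uniformizer $\varpi$. Let $T$ be a free $\calO$-module of finite rank with a continuous action of $G_{\Qp}$, and put $V=T[1/p]$. We impose no condition from $p$-adic Hodge theory, but we make the following assumption.

\vs
\noindent
\underline{\textbf{(H.irr)}} $T$ has rank at least $2$, and $T/\varpi T$ is an absolutely irreducible representation of $G_{\Qp(\mu_p)}$.
\vs

Let $\DD(T)$ be the $(\vp,\Gamma)$-module of $T$, so that $\HIw(\Qp,T)=\DD(T)^{\psi=1}$. If we think of $z\in\DD(T)$ as a measure on $\Zp$, then $\psi^n((1+\pi)^{-x}z)$ is its restriction to $x+p^n\Zp$, rescaled to a measure on $\Zp$. We consider the classes for which, at every rational point $x=r/s$ and for large $n$, this measure splits into a term governed by $r$ modulo $s$ and a term governed by $s$ modulo $Nr$.

More precisely, let $N\ge1$ be prime to $p$. A \emph{weight} of level $N$ is a continuous character $\delta:\Qp^\times\to\calO^\times$ such that $\delta(p^m)=1$ whenever $p^m\equiv1\bmod N$. For $\lambda\in\calO^\times$, a \emph{$\lambda$-family} is a function $Z:\Zloc/\ZZ\to\DD(T)$ such that $\psi Z(px)=\lambda Z(x)$. Once normal bases are chosen, a $1$-family is a collection of semi-local Iwasawa classes over $\QQ(\mu_m)\otimes\Qp$, one for each $m$ prime to $p$. No relation between different $m$ is required.

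\begin{defn}\label{defn:rec}
A class $z\in\HIw(\Qp,T)$ is \emph{reciprocal} of level $N$ and weight $\delta$ if there are a $1$-family $Z$ and a $\delta(p)^{-1}$-family $Z'$ such that
\begin{equation}
\psi^n\left((1+\pi)^{-x}z-Z(x)+\delta(x)^{-1}\sigma_x^2\,Z'\!\left(\frac{-1}{Nx}\right)\right)\longrightarrow0
\tag{$R$}\label{eq:R}
\end{equation}
as $n\to\infty$, uniformly in $x\in\Zloc^\times$. Here, $\sigma_x\in\Gamma$ is the element on which the cyclotomic character $\chi$ takes the value $x$. We write $\calR_{N,\delta}(T)$ for the $\calO$-module of such classes.
\end{defn}

This definition makes sense in every rank. Our main result is a $p$-adic counterpart of the converse theorem of Weil \cite{weil}.

\begin{mainthm}\label{thm:A}
Assume \textup{(H.irr)}. The following are equivalent.
\begin{enumerate}[(a)]
\item There is a non-zero reciprocal class of level $N$ and weight $\delta$.
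\item The rank of $T$ is $2$, we have $\delta=\chi^{-1}\det T$, and $V\otimes_E\Qpbar$ is the restriction of an odd continuous representation $\rho$ of $G_\QQ$ whose prime-to-$p$ conductor $N(\rho)$ divides $N$.
\end{enumerate}
\end{mainthm}

The solutions also determine $\rho$, through distribution relations of the kind satisfied by an Euler system.

\begin{mainthm}\label{thm:B}
Suppose that the conditions of Theorem~\ref{thm:A} hold, and enlarge $E$ if necessary.
\begin{enumerate}[(i)]
\item The module $\calR_{N,\delta}(T)$ is free of finite rank over $\calO$ and saturated in $\HIw(\Qp,T)$.
\item It carries an action of the Hecke operators away from $Np$. The systems of eigenvalues correspond to the representations $\rho$ in \textup{(b)}. The rank of the eigenspace of $\rho$ is twice the number of divisors of $N/N(\rho)$.
\item If $z$ lies in this eigenspace, the family $Z$ in \eqref{eq:R} may be chosen so that $Z(0)=z$ and
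\begin{equation}\label{eq:euler}
\Tr\rho(\Frob_\ell)\,Z(x)=\sigma_\ell\sum_{\ell y=x}Z(y)+\frac{\det\rho(\Frob_\ell)}{\ell}\,\sigma_\ell^{-1}Z(\ell x)
\end{equation}
for all primes $\ell\nmid Np$ and all $x\in\Zloc/\ZZ$.
\end{enumerate}
\end{mainthm}

For a newform $f=\sum a_nq^n$ of weight $k\ge2$, let $N_f$ be the prime-to-$p$ part of its level and let $\rho_f$ be the representation with $\Tr\rho_f(\Frob_\ell)=a_\ell$. The localizations at $p$ of Kato's zeta elements for $\rho_f$ form a $\Qpbar$-vector space $\calZ(f)$, whose definition is recalled in \S\ref{S:compare}.

\begin{mainthm}\label{thm:C}
Assume \textup{(H.irr)}, and suppose that $V$ is two-dimensional and de Rham with Hodge--Tate weights $0$ and $k-1\ge1$. If $\delta=\chi^{-1}\det T$ is a weight of level $N$, then
\[
\calR_{N,\delta}(T)\otimes_\calO\Qpbar=\bigoplus_f\ \bigoplus_{d\mid N/N_f}\sigma_d^{-1}\calZ(f),
\]
where $f$ runs over the newforms of weight $k$ such that $N_f\mid N$ and $\rho_f|_{G_{\Qp}}\cong V\otimes_E\Qpbar$.
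\end{mainthm}

The proofs rely on the $p$-adic Langlands correspondence and on Emerton's local-global compatibility theorem \cite{emerton11}. Theorem~\ref{thm:C} also uses the identification of Kato's class with a modular symbol, due to Zhou \cite{zhou} and Colmez--Wang \cite{colmezwang}. These results start from a class in the cohomology of modular curves. The new step is to construct such a class from \eqref{eq:R}, although no action of $\GL_2(\Qp)$ is available at the outset and the law holds only in the limit. We do not treat residually reducible representations.

We proceed as follows. The results that we quote are stated in \S\ref{S:notation}. In \S\ref{S:law}, we show that \eqref{eq:R} becomes a cocycle relation at each finite precision. This gives an injective map $\Theta$ from reciprocal classes to homomorphisms into completed cohomology that are equivariant for the Borel subgroup. We invert $\Theta$ in \S\ref{S:inverse} and deduce Theorems~\ref{thm:A} and~\ref{thm:B} in \S\ref{S:main}. In \S\ref{S:compare}, we discuss earlier work and prove Theorem~\ref{thm:C}. The appendix contains the statement on generators of congruence subgroups that is used in \S\ref{S:law}.

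\section{Notation}\label{S:notation}
\subsection{$(\vp,\Gamma)$-modules and Iwasawa cohomology}
We write $\FF=\calO/\varpi$, $F_\infty=\Qp(\mu_{p^\infty})$, $\Gamma=\Gal(F_\infty/\Qp)$ and $\Lambda=\calO[[\Gamma]]$. Characters of $G_{\Qp}$ are viewed as characters of $\Qp^\times$ by class field theory, normalized so that $\chi(x)=x|x|_p$. The Hodge--Tate weight of $\chi$ is $1$, and $\Frob_\ell$ denotes an arithmetic Frobenius element. If $T$ has rank $2$, we put $\delta_T=\chi^{-1}\det T$.

The module $\DD(T)$ is free over the $\varpi$-adic completion of $\calO[[\pi]][1/\pi]$, on which $\vp(\pi)=(1+\pi)^p-1$ and $\sigma_a(\pi)=(1+\pi)^a-1$. It is given the weak topology: if $D_0$ is the $\calO[[\pi]]$-span of a basis, the modules $\varpi^s\DD(T)+\pi^rD_0$ form a basis of neighbourhoods of $0$. The usual left inverse $\psi$ of $\vp$ satisfies
\begin{equation}\label{eq:expand}
w=\sum_{a=0}^{p^n-1}(1+\pi)^a\vp^n\psi^n\left((1+\pi)^{-a}w\right)
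\end{equation}
for all $w\in\DD(T)$. We identify $\HIw(\Qp,T)=\varprojlim H^1(\Qp(\mu_{p^n}),T)$ with $\DD(T)^{\psi=1}$ by Fontaine's theorem \cite[Th\'eor\`eme~II.1.3]{cc}. Under (H.irr), we have $\DD(T)^{\vp=1}=T^{G_{F_\infty}}=0$, and so $\HIw(\Qp,T)$ has no $\Lambda$-torsion.

\begin{lem}\label{lem:vanish}
Let $w$ be an element of $\DD(T)$ or of $\DD(T/\varpi^sT)$. If $\psi^n((1+\pi)^{-a}w)\to0$ as $n\to\infty$, uniformly in $a\in\ZZ$, then $w=0$.
\end{lem}
\begin{proof}
If $p^j$ divides $r$, then $\vp(\pi^r)\equiv\pi^{pr}\bmod p^j$. Hence $\varpi^j\DD(T)+\pi^rD_0$ is stable under $\vp$ when $r$ is a large multiple of $p^j$. By \eqref{eq:expand}, $w$ lies in each of these neighbourhoods, or in its image modulo $\varpi^s$.
\end{proof}

\subsection{Representations of the Borel subgroup}
Let $G=\GL_2(\Qp)$ and let $B$ be its upper triangular subgroup. We put
\[
t=\mat p001,\qquad u(b)=\mat1b01,\qquad \bar u(c)=\mat10c1,\qquad W=\mat0{-1}N0.
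\]
Let $K(p^n)$ and $K_0(p^n)$ be the subgroups of $\GL_2(\Zp)$ of matrices that are respectively trivial and upper triangular modulo $p^n$.

Let $\XX=\XX_\delta(T)$ be the module of bounded sequences $w=(w_n)_{n\in\ZZ}$ in $\DD(T)$ such that $\psi w_{n+1}=w_n$, with the product topology. This is the module $\DD(T)^\sharp\boxtimes\Qp$ of \cite{colmezmir}. It is profinite, and $B$ acts on it continuously by
\[
(tw)_n=w_{n+1},\qquad(\diag(a,1)w)_n=\sigma_aw_n,\qquad(u(b)w)_n=(1+\pi)^{bp^n}w_n,
\]
where $a\in\Zp^\times$ and $bp^n\in\Zp$, the centre acting by $\delta$. We write $\pr(w)=w_0$, so that $\pr\circ\,t^{-1}=\psi\circ\pr$. We shall use the two duals
\[
\Omega=\Omega_\delta(T)=\Hom^{\rm cts}_\calO(\XX,E/\calO),\qquad\Pi_\delta(T)=\Hom^{\rm cts}_\calO(\XX,E).
\]
The first is a smooth, $\varpi$-divisible representation of $B$. The second is a Banach space whose unit ball is the Tate module of the first.

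\begin{theorem}[Colmez, Berger]\label{thm:colmez}
Suppose that $T/\varpi T$ is absolutely irreducible of dimension at least $2$.
\begin{enumerate}[(i)]
\item The representation $\Omega[\varpi]$ of $B$ is absolutely irreducible.
\item If $\Omega[\varpi]\otimes\Fbar$ is a subquotient of $\tau|_B$ for an irreducible admissible $\Fbar$-representation $\tau$ of $G$, then $T$ has rank $2$, $\tau$ is supersingular and $\tau|_B\cong\Omega[\varpi]\otimes\Fbar$.
\item If $T$ has rank $2$ and $\delta=\delta_T$, the action of $B$ on $\XX$ extends to a continuous action of $G$, for which $\Omega[\varpi]$ is supersingular.
\item The topological $B$-module $\XX_\delta(T)$ determines $\delta$ and $T$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (i) and (ii), see \cite{berger10a,berger10b}. Part (iii) is \cite[Th\'eor\`eme~II.3.1]{colmez} combined with \cite{berger10a}. For (iv), see \cite[\S III.3]{colmezmir}; we recall the argument. We have $\XX(T)/\varpi^s=\XX(T/\varpi^sT)$ by \textit{loc.\ cit.} The kernel of $\pr$ on this module is stable under $u(\ZZ)$, and $t^{-n}$ tends to $0$ uniformly on it. By Lemma~\ref{lem:vanish}, a continuous $B$-isomorphism therefore respects these kernels. After inverting $\pi$, it induces an isomorphism between the modules $\DD(T/\varpi^sT)$ that commutes with $\Gamma$ and $\psi$, and hence with $\vp$. We then let $s$ tend to infinity.
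\end{proof}

\begin{theorem}[Pa\v sk\=unas]\label{thm:paskunas}
Let $\tau$ be an irreducible supersingular $\Fbar$-representation of $G$.
\begin{enumerate}[(i)]
\item Every $B$-equivariant map from $\tau$ to a smooth representation of $G$ is $G$-equivariant.
\item Every extension, in either order, between $\tau$ and an irreducible admissible representation not isomorphic to $\tau$ is split.
\end{enumerate}
\end{theorem}
\begin{proof}
These are \cite[Theorem~1.1]{paskunas07} and \cite[Corollary~1.2]{paskunas14}.
\end{proof}

We shall also use that an admissible smooth $\varpi$-power torsion representation of $G$ is the union of its subrepresentations of finite length \cite[Theorem~2.3.8]{emerton10}.

\subsection{Completed cohomology of modular curves}
Let $\Delta$ be the group of matrices in $\GL_2(\ZZ[1/p])$ with positive determinant whose bottom row is congruent to $(0,1)$ modulo $N$. Its closure in $G$ is $G^+=\{g:\det g\in p^\ZZ\}$. We put $B^+=B\cap G^+$ and
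\[
\Delta(n)=\Delta\cap K(p^n)=\Gamma_1(N)\cap\Gamma(p^n).
\]
The modular curve of tame level $\Gamma_1(N)$ and full level $p^n$ is $Y_n=\Delta\backslash(\mathfrak H\times G/K(p^n))$, where $\mathfrak H$ is the upper half plane. Then
\[
\calH=\varinjlim H^1(Y_n,E/\calO),\qquad\calH_c=\varinjlim H^1_c(Y_n,E/\calO)
\]
are admissible smooth representations of $G$, and $\widetilde H=\Hom_\calO(E/\calO,\calH)[1/p]$ is Emerton's completed cohomology.

Let $\Div^0$ be the group of divisors of degree zero on $\PP^1(\QQ)$, and write $\{x,y\}=(x)-(y)$. The neutral components $\Delta(n)\backslash\mathfrak H$ give the modules
\[
\calH^+=\varinjlim\Hom(\Delta(n),E/\calO),\qquad\calH_c^+=\varinjlim\Hom_{\Delta(n)}(\Div^0,E/\calO)
\]
(see \cite[Proposition~4.2]{ashstevens}). The map $\calH^+_c\to\calH^+$ sends $m$ to $\gamma\mapsto m\{\gamma0,0\}$. The group $\Delta$ acts on $\calH^+$ by $(g\phi)(\gamma)=\phi(g^{-1}\gamma g)$ and on $\calH_c^+$ through $\Div^0$. These actions extend to smooth actions of $G^+$, and we have $\calH=\Ind_{G^+}^G\calH^+$ and $\calH_c=\Ind_{G^+}^G\calH_c^+$. As $G/G^+=B/B^+=\Zp^\times$, Frobenius reciprocity gives
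\begin{equation}\label{eq:frob}
\Hom_B(\Omega,\calH)=\Hom_{B^+}(\Omega,\calH^+).
\end{equation}
If $X$ is a profinite $\calO$-module with a continuous action of $G$ and $X^\vee$ is its Pontryagin dual, it also gives
\begin{equation}\label{eq:symb}
\Hom_G(X^\vee,\calH_c)=\Hom_\Delta(\Div^0,X)=:\Symb(X).
\end{equation}

For $\ell\nmid Np$, there are Hecke operators $\hT_\ell$ and $\hS_\ell$ on $\calH$ and $\calH_c$, which commute with $G$. We normalize them so that, for $\Phi\in\Symb(X)$,
\begin{equation}\label{eq:hecke}
\begin{split}
(\hS_\ell\Phi)\{x,y\}&=\mat\ell00\ell\gamma_\ell^{-1}\,\Phi\{\gamma_\ell x,\gamma_\ell y\},\\
(\hT_\ell\Phi)\{x,y\}&=\sum_{b=0}^{\ell-1}\mat\ell{-b}01\Phi\left\{\frac{x+b}\ell,\frac{y+b}\ell\right\}+\mat{\ell^{-1}}001(\hS_\ell\Phi)\{\ell x,\ell y\},
\end{split}
\end{equation}
where $\gamma_\ell\in\Gamma_0(N)$ has lower right entry congruent to $\ell$ modulo $N$. Attached to each system of eigenvalues in $\widetilde H$ is an odd semisimple representation $\rho$ of $G_\QQ$, unramified outside $Np$, such that $\rho(\Frob_\ell)$ has trace $\hT_\ell$ and determinant $\ell\hS_\ell$. We write $\widetilde H[\rho]$ for the corresponding eigenspace. The same holds modulo $\varpi$.

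\begin{theorem}[Emerton]\label{thm:emerton}
Let $\rho:G_\QQ\to\GL_2(E)$ be continuous, odd and unramified outside $Np$. Let $T'$ be a lattice in $\rho|_{G_{\Qp}}$, and assume that $T'/\varpi T'$ is absolutely irreducible. Suppose that $\widetilde H[\rho]\ne0$, or that $\bar\rho$ is absolutely irreducible on $G_{\QQ(\mu_p)}$. Then, as representations of $G$,
\[
\widetilde H[\rho]\cong\Pi_{\delta_{T'}}(T')^{\oplus2m},
\]
where $m$ is the number of divisors of $N/N(\rho)$ if $N(\rho)\mid N$, and $m=0$ otherwise.
\end{theorem}
\begin{proof}
The representation $\rho$ is promodular: by definition in the first case, and by \cite{kw} and \cite[Theorem~1.2.3]{emerton11} in the second. The statement then follows from \cite[Theorem~1.2.1]{emerton11} on taking invariants under the tame level subgroup. The factor $2$ is the dimension of $\rho$, and $m$ is the dimension of the space of oldvectors.
\end{proof}

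\begin{remark}
The conventions in \cite{colmez,emerton11} differ from ours by a duality and a twist. With ours, $\XX_{\delta_T}(T)$ is the module $\DD(T)^\natural\boxtimes\PP^1$ of \cite{colmez}, and the eigenspace $\widetilde H[\rho_f]$ contains the classes of $f$.
\end{remark}

\section{Analysis of the reciprocity law}\label{S:law}
From now on, we assume (H.irr) and fix a weight $\delta$ of level $N$. In this section, $z$ is a reciprocal class and $Z,Z'$ are as in Definition~\ref{defn:rec}. The rank of $T$ is arbitrary.

\subsection{Reformulation in $\XX$}
Let $\tilde z\in\XX$ be the constant sequence with value $z$; it is fixed by $t$. We identify $\Zloc/\ZZ$ with $\QQ/\ZZ[1/p]$. Multiplication by $p$ is a bijection of this group with finite orbits. If $Y$ is a $\lambda$-family and $x\in\QQ$, the sequence $\tilde Y(x)=(\lambda^{-n}Y(p^nx))_n$ is therefore bounded, and it lies in $\XX$. It satisfies
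\begin{equation}\label{eq:family}
\tilde Y(x+b)=\tilde Y(x)\quad(b\in\ZZ[1/p]),\qquad\tilde Y(px)=\lambda\,t\,\tilde Y(x).
\end{equation}
Conversely, a function $\tilde Y:\QQ\to\XX$ satisfying \eqref{eq:family} comes from the $\lambda$-family $\pr\circ\tilde Y$.

Put $Z^*=\delta(-1)\sigma_N^{-1}Z'$, which is again a $\delta(p)^{-1}$-family. For $x\in\Zloc^\times$, we write $x^*=-1/(Nx)$ and $d_x=\diag(-Nx,-1/x)$. The matrix $d_x$ acts on $\XX$ as $\delta(-x)^{-1}\sigma_{Nx^2}$. Consider
\begin{equation}\label{eq:error}
\epsilon(x)=u(-x)\tilde z-\tilde Z(x)+d_x\tilde Z^*(x^*)\in\XX.
\end{equation}
Then $\pr\epsilon(x)$ is the expression inside the brackets in \eqref{eq:R}. For $n\ge j$, the $j$-th coordinate of $t^{-n}\epsilon(x)$ is $\psi^{n-j}\pr\epsilon(x)$. Hence \eqref{eq:R} is equivalent to
\begin{equation}\label{eq:RX}
t^{-n}\epsilon(x)\longrightarrow0\ \text{ in }\XX,\text{ uniformly in }x\in\Zloc^\times.
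\end{equation}
The link with modular transformations is the identity
\begin{equation}\label{eq:matrix}
t^{-n}\,u(-x)\,W\,u(x^*)\,t^n=\mat{-Nx}0{Np^n}{-1/x}\equiv d_x\mod p^n.
\end{equation}

\subsection{A cocycle at finite precision}
The open $\calO$-submodules $U\subset\XX$ that are stable under $B\cap\GL_2(\Zp)$ form a basis of neighbourhoods of $0$. Fix such a $U$ and put $M=\XX/U$. Choose $e\ge1$ so large that $B\cap K(p^e)$ acts trivially on $M$ and that
\begin{equation}\label{eq:inU}
t^{-n}\epsilon(x)\in U\quad\text{for all }n\ge e\text{ and }x\in\Zloc^\times.
\end{equation}
The second condition is where we need the convergence in \eqref{eq:R} to be uniform.

Let $K_e=p^\ZZ K_0(p^e)$. We let $K_e$ act on $M$, the scalar $p$ by $\delta(p)$ and $K_0(p^e)$ through its upper triangular reduction modulo $p^e$. This extends the action of $B\cap K_e$. The rational elements of $K_e$ also permute $\Zloc$ by fractional linear transformations. The group of scalars
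\[
C=\{p^m:p^m\equiv1\bmod N\}\subset\Delta
\]
acts trivially on both $M$ and $\Zloc$. Let $\calS_e\subset K_e$ be the set of products of an element of $C$ with a matrix
\begin{equation}\label{eq:special}
g=p^{-n}\,t^{-n}u(-a)\,W\,u(a')\,t^n=p^{-n}\mat{-Na}{-(1+Naa')/p^n}{Np^n}{Na'},
\end{equation}
where $n\ge e$ and $a,a'$ are integers with $Naa'\equiv-1\bmod p^n$. Finally, for $y\in\QQ$, we define
\[
\xi(y)=u(y)\tilde Z(y),\qquad\xi^*(y)=u(y)\tilde Z^*(y).
\]

\begin{lem}\label{lem:transform}
For all $g\in\calS_e$ and $y\in\Zloc$, we have the equality
\[
\xi(gy)=g\,\xi^*(y)+u(g\infty)\tilde z\quad\text{in }M.
\]
\end{lem}
\begin{proof}
We may assume that $g$ is given by \eqref{eq:special}. Define $x\in\Zloc^\times$ by $x^*=a'+p^ny$. Then $gy=(x-a)/p^n$ and $g\infty=-a/p^n$. Since $gy\in\Zp$, \eqref{eq:inU} shows that $u(gy)t^{-n}\epsilon(x)\in U$. We compute the images of the three terms of \eqref{eq:error} by means of \eqref{eq:family}:
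\begin{align*}
u(gy)\,t^{-n}u(-x)\tilde z&=u(-a/p^n)\,t^{-n}\tilde z=u(g\infty)\tilde z,\\
u(gy)\,t^{-n}\tilde Z(x)&=u(gy)\tilde Z(x/p^n)=\xi(gy),\\
u(gy)\,t^{-n}d_x\tilde Z^*(x^*)&=\delta(p)^{-n}\,u(gy)\,d_x\,u(-y)\,\xi^*(y).
\end{align*}
The matrix $u(-gy)(p^ng)u(y)$ is the left-hand side of \eqref{eq:matrix}. Thus $u(gy)d_xu(-y)\equiv p^ng\bmod p^e$, and the third term is equal to $g\xi^*(y)$ in $M$.
\end{proof}

\begin{prop}\label{prop:cocycle}
For every $\gamma\in\Delta\cap K_e$, the element
\[
c_U(\gamma)=\xi(\gamma y)-\gamma\,\xi(y)\in M
\]
is independent of $y\in\Zloc$. The map $c_U$ is a $1$-cocycle, and
\begin{equation}\label{eq:cvalue}
c_U(gh^{-1})=u(g\infty)\tilde z-gh^{-1}\,u(h\infty)\tilde z
\end{equation}
for all $g,h\in\calS_e$. It depends on $z$, but not on the choice of $Z$ and $Z'$.
\end{prop}
\begin{proof}
The $\gamma\in\Delta\cap K_e$ for which $\xi(\gamma y)-\gamma\xi(y)$ is constant form a subgroup, on which this constant is a cocycle. Let $g,h\in\calS_e$. We apply Lemma~\ref{lem:transform} to $g$ and to $h$ at the point $h^{-1}y$, and eliminate $\xi^*(h^{-1}y)$. This shows that $\xi(gh^{-1}y)-gh^{-1}\xi(y)$ is the right-hand side of \eqref{eq:cvalue}. By Proposition~\ref{prop:generation}, the elements $gh^{-1}$ lie in $\Delta\cap K_e$ and generate it. All the assertions follow.
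\end{proof}

\subsection{The map $\Theta$}
Let $v\in\Omega$ and choose $U$ inside its kernel. The group $\Delta(e)$ acts trivially on $M$, so
\begin{equation}\label{eq:theta}
\gamma\longmapsto v(c_U(\gamma))=v\left(\xi(\gamma0)-\xi(0)\right)
\end{equation}
is a homomorphism from $\Delta(e)$ to $E/\calO$. Its class $\theta_z(v)\in\calH^+$ is independent of $U$ and $e$. By Proposition~\ref{prop:cocycle}, it depends only on $z$ and $v$, and it is $\calO$-linear in both.

\begin{lem}
The map $\theta_z:\Omega\to\calH^+$ is $B^+$-equivariant.
\end{lem}
\begin{proof}
Let $v$, $U$ and $e$ be as above. The group $B^+$ is generated by $t$ and by $B^+\cap K_e$, which does not depend on $e$. By \eqref{eq:family}, we have $\xi(y/p)=t^{-1}\xi(y)$ for all $y\in\QQ$. So, for $\gamma\in\Delta(n)$ with $n$ large,
\[
\theta_z(v)(t^{-1}\gamma t)=v\left(t^{-1}(\xi(\gamma0)-\xi(0))\right)=\theta_z(tv)(\gamma).
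\]
Now let $b\in B^+\cap K_e$. As $\Delta$ is dense in $G^+$, there is an element $g\in\Delta\cap bK(p^e)$. It lies in $K_e$ and acts on $M$ as $b$ does. The class $\theta_z(v)$ is fixed by $\Delta(e)$, and hence by its closure $G^+\cap K(p^e)$. Thus $b\theta_z(v)=g\theta_z(v)$. For $\gamma\in\Delta(e)$, the cocycle relation gives $c_U(g^{-1}\gamma g)=g^{-1}c_U(\gamma)$, which says that $g\theta_z(v)=\theta_z(bv)$.
\end{proof}

In view of \eqref{eq:frob}, the assignment $z\mapsto\theta_z$ defines an $\calO$-linear map
\[
\Theta:\calR_{N,\delta}(T)\longrightarrow\Hom_B(\Omega,\calH).
\]

\begin{theorem}\label{thm:injective}
The map $\Theta$ is injective.
\end{theorem}
\begin{proof}
Suppose that $\theta_z=0$ and fix $U$. Since $M$ is finite, we may increase $e$ so that $c_U$ vanishes on $\Delta(e)$. Let $n\ge e$ and let $a$ be an integer prime to $p$. Let $g$ be the matrix \eqref{eq:special}, with $a'$ chosen so that $Naa'\equiv-1\bmod p^{n+e}$. Let $h$ be defined in the same way, with $a+p^n$ in place of $a$. Both $p^ng$ and $p^nh$ are congruent to $d_a$ modulo $p^e$, so $gh^{-1}\in\Delta(e)$. Now \eqref{eq:cvalue} gives
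\[
(1-u(-1))\,t^{-n}u(-a)\tilde z\in U.
\]
Since $U$ is arbitrary, we find on applying $\pr$ that $\frac{\pi}{1+\pi}\,\psi^n((1+\pi)^{-a}z)$ tends to $0$, uniformly in the integers $a$ prime to $p$. Multiplication by $(1+\pi)/\pi$ is continuous on $\DD(T)$, so the same is true of $\psi^n((1+\pi)^{-a}z)$.

Put $w=(1-\vp\psi)z=(1-\vp)z$. For $n\ge1$, the element $\psi^n((1+\pi)^{-a}w)$ is zero if $p\mid a$, and is equal to $\psi^n((1+\pi)^{-a}z)$ otherwise. Lemma~\ref{lem:vanish} shows that $w=0$. Therefore $z\in\DD(T)^{\vp=1}=0$.
\end{proof}

\section{On the inverse of $\Theta$}\label{S:inverse}
\subsection{Supersingular representations in completed cohomology}
The following lemma is standard.

\begin{lem}\label{lem:ss}
\begin{enumerate}[(i)]
\item Let $\Omega'$ be an admissible smooth representation of $G$ whose irreducible subquotients are all supersingular. Then $\Hom_G(\Omega',\calH_c)\to\Hom_G(\Omega',\calH)$ is bijective.
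\item If the eigenspace of $\bar\rho$ in $\calH[\varpi]\otimes\Fbar$ contains a supersingular representation $\tau$, then $\bar\rho|_{G_{\Qp}}$ is irreducible over $\Fbar$.
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem~\ref{thm:paskunas}(ii), an admissible representation is functorially the direct sum of a part with only supersingular irreducible subquotients and a part with none. The cusps are infinitely ramified in the tower $(Y_n)$, so the first cohomology of the boundary vanishes in the limit and $\calH_c\to\calH$ is surjective. Its kernel is a quotient of the module of locally constant functions on the cusps. This module is parabolically induced, so it has no supersingular subquotient. This proves (i).

For (ii), part (i) lifts $\tau$ to the eigenspace of $\bar\rho$ in $\calH_c[\varpi]\otimes\Fbar$. As $H^0_c(Y_n,\Fbar)=0$, we have
\[
\Hom_{\GL_2(\Zp)}(\kappa,\calH_c[\varpi]\otimes\Fbar)=H^1_c(Y_1(N),\kappa^\vee)
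\]
for any irreducible $\GL_2(\Zp)$-subrepresentation $\kappa$ of $\tau$. Here $\kappa$ is a twist of $\mathrm{Sym}^r\Fbar^2$ with $0\le r\le p-1$. Because $\tau$ is supersingular, the Hecke operator at $p$ kills the resulting class. A twist of $\bar\rho$ therefore comes from an eigenform of level $N$ and weight $r+2\le p+1$ whose coefficient $a_p$ is not a unit (see \cite{ashstevens}). Such a form is cuspidal, and Fontaine's theorem \cite[Theorem~2.6]{edixhoven} gives the result.
\end{proof}

\begin{prop}\label{prop:global}
Suppose that $\calE=\Hom_B(\Omega,\calH)$ is non-zero. Then:
\begin{enumerate}[(i)]
\item $T$ has rank $2$ and $\calE$ is free of finite rank over $\calO$;
\item $\delta=\delta_T$, and if $\rho$ is attached to a system of Hecke eigenvalues in $\calE\otimes_\calO\Qpbar$, then $N(\rho)\mid N$ and $\rho|_{G_{\Qp}}\cong V\otimes_E\Qpbar$;
\item $\calE=\Hom_G(\Omega,\calH)$ for the action of $G$ given by Theorem~\ref{thm:colmez}(iii).
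\end{enumerate}
\end{prop}
\begin{proof}
(i) The module $\Omega$ is divisible and torsion. Hence $\calE$ is torsion-free and $\varpi$-adically complete, and restriction embeds $\calE/\varpi\calE$ into $\Hom_B(\Omega[\varpi],\calH[\varpi])$. In particular, the latter space is non-zero. By Theorem~\ref{thm:colmez}(i), $\Omega[\varpi]\otimes\Fbar$ embeds into $\calH[\varpi]\otimes\Fbar$. It is generated by one vector, so its image lies in a $G$-subrepresentation of finite length. By Theorem~\ref{thm:colmez}(ii), $T$ has rank $2$ and $\Omega[\varpi]\otimes\Fbar\cong\tau|_B$ with $\tau$ supersingular. By Theorem~\ref{thm:paskunas}(i), we obtain an embedding
\begin{equation}\label{eq:modp}
\calE\otimes_\calO\Fbar\hookrightarrow\Hom_G(\tau,\calH[\varpi]\otimes\Fbar).
\end{equation}
The target has finite dimension because $\calH$ is admissible. This proves (i).

(ii) After enlarging $E$, let $\theta\in\calE\setminus\varpi\calE$ be an eigenvector with Galois representation $\rho$. At least one exists, by (i). On Tate modules, $\theta$ induces a non-zero continuous $B$-equivariant map $\Pi_\delta(T)\to\widetilde H[\rho]$. By \eqref{eq:modp} and Lemma~\ref{lem:ss}(ii), $\bar\rho|_{G_{\Qp}}$ is absolutely irreducible. Theorem~\ref{thm:emerton} now shows that $N(\rho)\mid N$ and that there is a non-zero continuous $B$-equivariant map $\Pi_\delta(T)\to\Pi_{\delta_{T'}}(T')$, where $T'$ is a lattice in $\rho|_{G_{\Qp}}$. We scale this map so that it respects the unit balls and is non-zero modulo $\varpi$. Both unit balls have irreducible reduction, so it is an isomorphism between them. Theorem~\ref{thm:colmez}(iv) gives $T\cong T'$ and $\delta=\delta_{T'}$.

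(iii) Let $\theta\in\calE$, and let $J_s\subset\Omega\oplus\calH$ be the graph of its restriction to $\Omega[\varpi^s]$. Suppose that $J_{s-1}$ is stable under $G$. Then $J_s/J_{s-1}$ is the image of a $B$-equivariant map from the supersingular representation $\Omega[\varpi]$ to the smooth representation $(\Omega\oplus\calH)/J_{s-1}$ of $G$. By Theorem~\ref{thm:paskunas}(i), $J_s$ is stable under $G$. By induction, so is the graph of $\theta$.
\end{proof}

\subsection{Reciprocal classes from modular symbols}
We now suppose that $T$ has rank $2$ and that $\delta=\delta_T$, so that $G$ acts on $\XX$. Let $\Phi\in\Symb(\XX)$. The element $\Phi\{0,\infty\}$ is fixed by $t\in\Delta$. It is therefore the constant sequence $\tilde z_\Phi$ attached to a class $z_\Phi\in\HIw(\Qp,T)$.

\begin{prop}\label{prop:direct}
The class $z_\Phi$ is reciprocal, and we may take $Z(x)=\pr\left(u(-x)\Phi\{x,\infty\}\right)$ in \eqref{eq:R}. Furthermore, $\Theta(z_\Phi)$ is the image of $\Phi$ under
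\[
\Symb(\XX)=\Hom_G(\Omega,\calH_c)\longrightarrow\Hom_G(\Omega,\calH).
\]
\end{prop}
\begin{proof}
For $x\in\QQ$, define
\[
\tilde Z(x)=u(-x)\,\Phi\{x,\infty\},\qquad\tilde Z^*(x)=u(-x)\,W^{-1}\Phi\{Wx,0\}.
\]
Let $b\in\ZZ[1/p]$. The elements $u(b)$ and $t$ of $\Delta$ fix $\infty$, so $\tilde Z$ satisfies \eqref{eq:family} with $\lambda=1$. The elements $Wu(b)W^{-1}=\bar u(-Nb)$ and $t$ of $\Delta$ fix $0$. Moreover, $W(px)=t^{-1}Wx$ and $W^{-1}t^{-1}W=p^{-1}t$. Hence $\tilde Z^*$ satisfies \eqref{eq:family} with $\lambda=\delta(p)^{-1}$.

Let $x\in\Zloc^\times$. The relation $\{x,\infty\}=\{x,0\}+\{0,\infty\}$ gives
\[
\tilde Z(x)=u(-x)Wu(x^*)\,\tilde Z^*(x^*)+u(-x)\tilde z_\Phi.
\]
Substituting this into \eqref{eq:error}, we obtain
\[
t^{-n}\epsilon(x)=\left(d_x-t^{-n}u(-x)Wu(x^*)t^n\right)t^{-n}\tilde Z^*(x^*),
\]
where the difference is one of operators on $\XX$. By \eqref{eq:matrix}, the two matrices lie in $\GL_2(\Zp)$ and are congruent modulo $p^n$. The action map $\GL_2(\Zp)\times\XX\to\XX$ is uniformly continuous, as its source is compact. This proves \eqref{eq:RX}.

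With this choice of families, $\xi(y)=\Phi\{y,\infty\}$. So \eqref{eq:theta} becomes $\gamma\mapsto v(\Phi\{\gamma0,0\})$, which is the image of $v\circ\Phi\in\calH_c^+$ in $\calH^+$.
\end{proof}

\begin{corollary}\label{cor:iso}
If $T$ has rank $2$ and $\delta=\delta_T$, then both maps in
\[
\Symb(\XX)\xrightarrow{\ \Phi\mapsto z_\Phi\ }\calR_{N,\delta}(T)\xrightarrow{\ \Theta\ }\Hom_G(\Omega,\calH)
\]
are isomorphisms.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:global}(iii), $\Theta$ takes values in $\Hom_G(\Omega,\calH)$. The composite is bijective by Proposition~\ref{prop:direct} and Lemma~\ref{lem:ss}(i), and $\Theta$ is injective by Theorem~\ref{thm:injective}.
\end{proof}

\section{The converse theorem}\label{S:main}
The conditions in Definition~\ref{defn:rec} are $\calO$-linear. Hence the formation of $\calR_{N,\delta}(T)$ commutes with finite extensions of $E$, and we may enlarge $E$ freely.

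\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that (a) holds. By Theorem~\ref{thm:injective}, $\Hom_B(\Omega,\calH)$ is non-zero. Parts (i) and (ii) of Proposition~\ref{prop:global} then give (b).

Suppose that (b) holds. By (H.irr), $\bar\rho$ is absolutely irreducible on $G_{\QQ(\mu_p)}$, so Theorem~\ref{thm:emerton} applies to $\rho$ with $T'=T$. We let the Hecke operators act on $\calR_{N,\delta}(T)$ through Corollary~\ref{cor:iso}. Passing to Tate modules, we have
\begin{equation}\label{eq:eigenspace}
\calR_{N,\delta}(T)[\rho]\otimes_\calO E\cong\Hom_G^{\rm cts}\left(\Pi_\delta(T),\widetilde H[\rho]\right).
\end{equation}
The continuous endomorphisms of the representation $\Pi_\delta(T)$ are scalars, since the reduction of its unit ball is absolutely irreducible. So the space \eqref{eq:eigenspace} has dimension $2m$, where $m\ge1$ is the number of divisors of $N/N(\rho)$.
\end{proof}

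\begin{remark}
If $V$ extends to a representation $\rho$ as in \textup{(b)}, then $\delta_T$ is automatically a weight of level $N$, because the prime-to-$p$ conductor of $\det\rho$ divides $N(\rho)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The rank is finite by Theorem~\ref{thm:injective} and Proposition~\ref{prop:global}(i). Suppose that a reciprocal class $z$ is divisible by $\varpi$ in $\HIw(\Qp,T)$. By \eqref{eq:cvalue} and Proposition~\ref{prop:generation}, each $c_U$ takes values in $\varpi M$. Then $\Theta(z)$ vanishes on $\Omega[\varpi]$, so it is divisible by $\varpi$. By Corollary~\ref{cor:iso}, $z\in\varpi\calR_{N,\delta}(T)$. This proves (i).

Part (ii) follows from Proposition~\ref{prop:global}(ii) and \eqref{eq:eigenspace}.

For (iii), write $z=z_\Phi$ and take $Z$ as in Proposition~\ref{prop:direct}, so that $Z(0)=z$. We evaluate \eqref{eq:hecke} at $\{x,\infty\}$, substitute $\Phi\{y,\infty\}=u(y)\tilde Z(y)$ and use the identities
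\[
\mat\ell{-b}01u\left(\frac{x+b}\ell\right)=u(x)\mat\ell001,\qquad\mat{\ell^{-1}}001u(\ell x)=u(x)\mat{\ell^{-1}}001.
\]
The operators $\hT_\ell$ and $\ell\hS_\ell$ act on $\Phi$ by the trace and the determinant of $\rho(\Frob_\ell)$. On applying $\pr\circ\,u(-x)$, we obtain \eqref{eq:euler}.
\end{proof}

\section{Comparison with earlier results}\label{S:compare}
Nakamura \cite{nakamura} and Rodrigues Jacinto \cite{rj} used the $p$-adic Langlands correspondence to prove a functional equation for Kato's zeta element. It is the analogue of the functional equation of a single $L$-function, and the involution that appears in it exists for every two-dimensional $T$, whether global or not. The law \eqref{eq:R} brings in the twists of conductor prime to $p$, as the hypotheses of Weil's theorem do.

The shape of \eqref{eq:R} is suggested by Zagier's quantum modular forms \cite{zagier} and by the complex reciprocity formulae for additive twists of Bettin \cite{bettin} and Nordentoft \cite{nordentoft}. Generation of arithmetic groups by opposite unipotent subgroups is a familiar tool in converse theorems with restricted ramification \cite{cps}. Kim and Sun \cite{kimsun} studied the related question of generating homology by modular symbols whose denominators are powers of $p$. The idea of viewing the symbol $\{0,\infty\}$ as a local Iwasawa class, which underlies Proposition~\ref{prop:direct}, is taken from \cite{zhou,colmezwang}. The fact that $\Symb(\XX)$ is non-zero precisely for global $T$ is essentially a restatement of Emerton's theorem.

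\subsection{The case of modular forms}
Let $f$ be a newform of weight $k\ge2$. In the notation of \cite{kato}, $\rho_f$ is a Tate twist of the representation $V(f^*)$ attached to the conjugate form. Kato \cite[Theorem~12.5]{kato} constructs a linear map $\gamma\mapsto\mathbf z_\gamma$ from the two-dimensional space $V(f^*)$ to its global Iwasawa cohomology. It sends the two eigenspaces of complex conjugation into opposite eigenspaces of $\sigma_{-1}$. Let $\calZ(f)\subset\HIw(\Qp,\rho_f)$ be obtained from its image by twisting and localizing at $p$. If $\rho_f|_{G_{\Qp}}\cong V\otimes_E\Qpbar$, the isomorphism is unique up to a scalar, so we may regard $\calZ(f)$ as a subspace of $\HIw(\Qp,T)\otimes_\calO\Qpbar$.

\begin{theorem}[Zhou, Colmez--Wang]\label{thm:zhou}
Suppose that $T$ is a lattice in $\rho_f|_{G_{\Qp}}$ satisfying \textup{(H.irr)}, and take $N=N_f$. Then $\calZ(f)$ is the set of classes $z_\Phi$, where $\Phi$ runs over the eigenspace of $\rho_f$ in $\Symb(\XX)\otimes_\calO\Qpbar$.
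\end{theorem}
\begin{proof}
This is the equality between Kato's class and the class defined by $\{0,\infty\}$ in completed cohomology, which is proved in \cite{zhou} and \cite{colmezwang}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We first show that the Hecke operators act semisimply on
\[
\calR_{N,\delta}(T)[1/p]\cong\Hom^{\rm cts}_G(\Pi_\delta(T),\widetilde H).
\]
Since $V$ is de Rham with distinct weights, $\Pi_\delta(T)$ has a non-zero locally algebraic vector \cite[\S VI.6]{colmez}. As $\Pi_\delta(T)$ is irreducible, evaluation at this vector embeds the space above into the locally algebraic vectors of $\widetilde H$. These are given by the cohomology of modular curves with algebraic coefficients \cite[Theorem~7.4.2]{emerton06}, on which the operators away from $Np$ are semisimple.

By Theorems~\ref{thm:A} and~\ref{thm:B}, the eigenspaces are indexed by the odd extensions $\rho$ of $V$ with $N(\rho)\mid N$. By the Fontaine--Mazur conjecture, which is known under (H.irr) (see \cite{kisin} or \cite[Theorem~1.2.4]{emerton11}), these are the representations $\rho_f$ in the statement.

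Fix such an $f$, and let $\Phi$ be a symbol of level $N_f$ in the eigenspace of $\rho_f$. For $d\mid N/N_f$, the map $\{x,y\}\mapsto\diag(d^{-1},1)\Phi\{dx,dy\}$ is a symbol of level $N$ with the same eigenvalues, and its class is $\sigma_d^{-1}z_\Phi$. By Theorem~\ref{thm:zhou}, the eigenspace of $\rho_f$ at level $N$ therefore contains each $\sigma_d^{-1}\calZ(f)$.

By Theorem~\ref{thm:B}(ii) at level $N_f$, the space $\calZ(f)$ has dimension $2$. It has a basis $z^\pm$ with $\sigma_{-1}z^\pm=\pm z^\pm$. Distinct positive integers prime to $p$ have distinct images in $\Zp^\times/\mu_{p-1}$, so the $\sigma_d^{-1}$ are linearly independent in each local factor of $\Lambda$. Since $\HIw(\Qp,T)$ has no $\Lambda$-torsion, the classes $\sigma_d^{-1}z^\pm$ are linearly independent. Their number is the dimension given by Theorem~\ref{thm:B}(ii), so they span the eigenspace.
\end{proof}

\begin{corollary}
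Let $V$ be two-dimensional and crystalline with Hodge--Tate weights $0$ and $k-1\ge1$, and assume \textup{(H.irr)}. If $\HIw(\Qp,T)$ contains a non-zero reciprocal class, then the eigenvalues of $\vp$ on $\DD_{\rm cris}(V)$ are algebraic numbers, all of whose complex absolute values are $p^{(1-k)/2}$.
\end{corollary}
\begin{proof}
By Theorems~\ref{thm:A} and~\ref{thm:C}, $V$ comes from a newform of weight $k$, whose level is prime to $p$ because $V$ is crystalline. The eigenvalues are the inverses of the roots of its Hecke polynomial at $p$, and Deligne's theorem applies.
\end{proof}

\begin{remark}
Let $f$ be non-ordinary at $p$, of level prime to $p$ and of weight $2\le k\le p+1$. By \cite[Theorem~2.6]{edixhoven}, inertia at $p$ acts on $\bar\rho_f$ through the $(k-1)$-th powers of the two fundamental characters of level $2$. These remain distinct over $\Qp(\mu_p)$ unless $p=2k-3$. Apart from this exception, \textup{(H.irr)} holds. In particular, it holds for every elliptic curve over $\QQ$ with good supersingular reduction at $p\ge5$, and for the forms considered in \cite[\S6.1]{lei} when $p\ge5$ and $p\ne2k-3$.
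\end{remark}

\appendix
\section{Results on congruence subgroups}
Let $A=\ZZ[1/p]$ and fix $e\ge1$. We keep the notation $C$, $K_e$ and $\calS_e$ of \S\ref{S:law}. Consider the subgroups
\[
P=C\,t^\ZZ\,u(A),\qquad P'=C\,t^\ZZ\,\bar u(NA)
\]
of $\Delta$, which fix $\infty$ and $0$ respectively.

\begin{theorem}[Vaserstein]\label{thm:vaserstein}
The group $\Delta\cap\SL_2(A)$ is generated by $u(A)$ and $\bar u(NA)$. Hence $\Delta$ is generated by $P$ and $P'$.
\end{theorem}
\begin{proof}
By \cite{vaserstein} (see also \cite{liehl}), the subgroup generated by $u(A)$ and $\bar u(NA)$ is normal in $\Delta\cap\SL_2(A)$, with quotient $SK_1(A,NA)$. This quotient is trivial by \cite{bms}.
\end{proof}

\begin{lem}\label{lem:cell}
We have $\calS_e=PP'W\cap K_e$.
\end{lem}
\begin{proof}
Since $\bar u(-Nb')W=Wu(b')$, the elements of $PP'W$ are, up to $C$, the matrices
\[
u(b)\,t^j\,W\,u(b')=\mat{Nb}{Nbb'-p^j}{N}{Nb'},\qquad b,b'\in A,\ j\in\ZZ.
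\]
Suppose that $p^n$ times this matrix lies in $K_0(p^e)$. The lower left entry gives $n\ge e$, and the determinant gives $j=-2n$. The diagonal entries show that $a=-p^nb$ and $a'=p^nb'$ are integers. The upper right entry gives $Naa'\equiv-1\bmod p^n$. So the matrix is of the form \eqref{eq:special}. The same formulae give the reverse inclusion.
\end{proof}

Theorem~\ref{thm:vaserstein} is not enough for \S\ref{S:law}, because \eqref{eq:R} controls only matrices that are $p$-adically close to $B$. The next result shows that these suffice.

\begin{prop}\label{prop:generation}
The elements $gh^{-1}$ with $g,h\in\calS_e$ lie in $\Delta\cap K_e$ and generate this group.
\end{prop}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:cell}. For the second, consider the bipartite graph with vertex set $\Delta/P\sqcup\Delta/P'$ in which $\gamma P$ is joined to $\gamma P'$ for every $\gamma\in\Delta$. It is connected by Theorem~\ref{thm:vaserstein}. We call $\gamma\infty$ the cusp of $\gamma P$, and $\gamma0$ the cusp of $\gamma P'$.

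\vs
\noindent
\underline{\textbf{(Step 1)}} We claim that if two distinct vertices $v,v'$ have a common neighbour, then they have common neighbours whose cusps are arbitrarily close in $\PP^1(\Qp)$ to the cusp of $v$. For $\lambda=1+bc\ne0$, we have
\[
u(b)\bar u(c)=\bar u(c/\lambda)\mat\lambda00{\lambda^{-1}}u(b/\lambda),\qquad
\bar u(c)u(b)=u(b/\lambda)\mat{\lambda^{-1}}00\lambda\bar u(c/\lambda).
\]
If $b\in A$, $c\in NA$ and $\lambda$ is a power of $p$, then $\lambda\in C$, and both diagonal matrices lie in $P\cap P'$. As $\Delta$ is transitive on edges, there are two cases.

Suppose that $v=P'$ and $v'=u(b)P'$ with $0\ne b\in A$. There are arbitrarily large $m$ for which $c=(p^m-1)/b$ lies in $NA$. With $\lambda=p^m$, the vertex $u(b)\bar u(c)P=\bar u(c/\lambda)P$ is adjacent to both $v'$ and $v$. Its cusp is $bp^m/(p^m-1)$, which tends to $0$.

Suppose that $v=P$ and $v'=\bar u(c)P$ with $0\ne c\in NA$. There are arbitrarily large $m$ for which $b=(p^m-1)/c$ lies in $A$. With $\lambda=p^m$, the vertex $\bar u(c)u(b)P'=u(b/\lambda)P'$ is adjacent to both $v'$ and $v$. Its cusp is $(p^m-1)/(cp^m)$, which tends to $\infty$. This proves the claim.

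\vs
\noindent
\underline{\textbf{(Step 2)}} Let $\gamma\in\Delta\cap K_e$. We show that there is a path $P=v_0,v_1,\ldots,v_{2r}=\gamma P$ with $r\ge1$ whose cusps all lie in the open set $K_e\infty\subset\PP^1(\Qp)$. If $\gamma\in P$, we take the path $P$, $u(p^{-e})P'$, $P$. Otherwise, we start with a path of minimal length. The cusps of its ends lie in $K_e\infty$. For $i=1,\ldots,2r-1$ in turn, minimality gives $v_{i-1}\ne v_{i+1}$. By Step~1, we may replace $v_i$ by a vertex whose cusp is so close to that of $v_{i-1}$ that it lies in $K_e\infty$.

\vs
\noindent
\underline{\textbf{(Step 3)}} As $\Qp=\Zp+A$, we have $B=(B\cap K_e)P$. The group $W^{-1}P'W$ agrees with $P$ up to scalars, so also $B=(B\cap K_e)W^{-1}P'W$.

If $v_i=\eta P$, then $\eta\infty\in K_e\infty$, so $\eta\in K_eB$. Hence $v_i$ contains an element $k_i\in K_e$. If $v_i=\eta P'$, then $\eta W\in K_eB$, and $v_iW=\eta W(W^{-1}P'W)$ contains an element $k_i\in K_e$. We choose $k_0=1$ and $k_{2r}=\gamma$. For $i$ even, the cosets $v_i$ and $v_{i\pm1}$ meet, so $k_i^{-1}k_{i\pm1}$ lies in $PP'W\cap K_e=\calS_e$. Therefore
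\[
\gamma=\prod_{j=0}^{r-1}\left(k_{2j}^{-1}k_{2j+1}\right)\left(k_{2j+2}^{-1}k_{2j+1}\right)^{-1}
\]
is a product of elements of the desired form.
\end{proof}

\begin{thebibliography}{BMS67}

\bibitem[AS86]{ashstevens} A.~Ash and G.~Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. \textbf{53} (1986).

\bibitem[BMS67]{bms} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967).

\bibitem[Ber10a]{berger10a} L.~Berger, \emph{Repr\'esentations modulaires de $\GL_2(\Qp)$ et repr\'esentations galoisiennes de dimension $2$}, Ast\'erisque \textbf{330} (2010).

\bibitem[Ber10b]{berger10b} L.~Berger, \emph{On some modular representations of the Borel subgroup of $\GL_2(\Qp)$}, Compos. Math. \textbf{146} (2010).

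\bibitem[Bet16]{bettin} S.~Bettin, \emph{On the reciprocity law for the twisted second moment of Dirichlet $L$-functions}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[BK90]{blochkato} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift, Vol.~I, Birkh\"auser, 1990.

\bibitem[CC99]{cc} F.~Cherbonnier and P.~Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[CPS94]{cps} J.~Cogdell and I.~Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem[Col10a]{colmezmir} P.~Colmez, \emph{$(\vp,\Gamma)$-modules et repr\'esentations du mirabolique de $\GL_2(\Qp)$}, Ast\'erisque \textbf{330} (2010).

\bibitem[Col10b]{colmez} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Qp)$ et $(\vp,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

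\bibitem[CW21]{colmezwang} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.

\bibitem[Edi92]{edixhoven} B.~Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992).

\bibitem[Eme06]{emerton06} M.~Emerton, \emph{A local-global compatibility conjecture in the $p$-adic Langlands programme for $\GL_{2/\QQ}$}, Pure Appl. Math. Q. \textbf{2} (2006).

\bibitem[Eme10]{emerton10} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque \textbf{331} (2010).

\bibitem[Eme11]{emerton11} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\QQ}$}, preprint, 2011.

\bibitem[Kat04]{kato} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

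\bibitem[KW09]{kw} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. \textbf{178} (2009).

\bibitem[KS]{kimsun} M.~Kim and H.-S.~Sun, \emph{Modular symbols and modular $L$-values with cyclotomic twists}, preprint.

\bibitem[Kis09]{kisin} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem[Lei15]{lei} A.~Lei, \emph{Bounds on the Tamagawa numbers of a crystalline representation over towers of cyclotomic extensions}, arXiv:1510.06450.

\bibitem[LLZ15]{llz} A.~Lei, D.~Loeffler and S.~L.~Zerbes, \emph{On the asymptotic growth of Bloch--Kato--Shafarevich--Tate groups of modular forms over cyclotomic extensions}, arXiv:1510.06441.

\bibitem[Lie81]{liehl} B.~Liehl, \emph{On the group $\SL_2$ over orders of arithmetic type}, J. Reine Angew. Math. \textbf{323} (1981).

\bibitem[Nak15]{nakamura} K.~Nakamura, \emph{Local $\varepsilon$-isomorphisms for rank two $p$-adic representations of $\Gal(\Qpbar/\Qp)$ and a functional equation of Kato's Euler system}, arXiv:1502.04924.

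\bibitem[Nor21]{nordentoft} A.~C.~Nordentoft, \emph{A note on additive twists, reciprocity laws and quantum modular forms}, Ramanujan J. \textbf{56} (2021).

\bibitem[Pa\v s07]{paskunas07} V.~Pa\v sk\=unas, \emph{On the restriction of representations of $\GL_2(F)$ to a Borel subgroup}, Compos. Math. \textbf{143} (2007).

\bibitem[Pa\v s14]{paskunas14} V.~Pa\v sk\=unas, \emph{Blocks for mod $p$ representations of $\GL_2(\Qp)$}, Automorphic forms and Galois representations, Vol.~2, Cambridge Univ. Press, 2014.

\bibitem[RJ17]{rj} J.~Rodrigues Jacinto, \emph{La conjecture $\epsilon$ locale de Kato en dimension $2$}, arXiv:1702.05637.

\bibitem[Vas72]{vaserstein} L.~N.~Vaserstein, \emph{On the group $\SL_2$ over Dedekind rings of arithmetic type}, Math. USSR-Sb. \textbf{18} (1972).

\bibitem[Wei67]{weil} A.~Weil, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen}, Math. Ann. \textbf{168} (1967).

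\bibitem[Zag10]{zagier} D.~Zagier, \emph{Quantum modular forms}, Quanta of maths, Clay Math. Proc. \textbf{11}, 2010.

\bibitem[Zho18]{zhou} Y.~Zhou, \emph{Completed cohomology and Kato's Euler system for modular forms}, arXiv:1812.03272.

\end{thebibliography}

\end{document}
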